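\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]

\title{Fractional Brownian fields, cut loci\\ and round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Riemannian manifold of dimension $n\geq3$ which indexes an $H$-fractional Brownian field for some $H>0$ is $(n-2)$-connected. If it is closed, it is therefore homeomorphic to a sphere. In every dimension $n\geq2$, a closed manifold indexing such a field with $2H>1/\lceil\log_2(2n)\rceil$ is isometric to a round sphere. In particular L\'evy's Brownian field exists on no other closed manifold, which answers a question of Kokkendorff. For surfaces the threshold $H=1/4$ is optimal, as we show by computing the fractional index of the projective plane.

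We also extend Venet's nonexistence theorem from the flat cylinder to all cylinders of revolution, and show that it fails for some arbitrarily small perturbations of the flat metric.
\end{abstract}

\section{Introduction}

An $H$-fractional Brownian field indexed by a metric space $(E,d)$ is a centred Gaussian field whose increments $X_x-X_y$ have variance $d^{2H}(x,y)$. It exists exactly when $d^{2H}$ is negative definite. This happens when $2H$ is at most a number $\beta_E$, called the \emph{fractional index} or the supremal negative type of $E$ (see Istas \cite{Istas}). Euclidean spaces have index $2$. Round spheres have index $1$, the field with $H=1/2$ being due to L\'evy \cite{Levy}.

Most obstructions known for closed manifolds concern $H=1/2$. Morozova and Chentsov \cite{MC} excluded non-round ellipsoids. Hjorth, Kokkendorff and Markvorsen \cite{HKM}, and later Venet \cite{Venet2}, excluded closed manifolds of dimension at least $2$ that are not simply connected. Kokkendorff \cite{Kok} excluded compact symmetric spaces other than spheres, and asked whether negative type characterises the round sphere.

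Less is known when $H$ is small. Venet \cite{Venet} proved that the flat cylinder $\mathbb S^1\times]0,\varepsilon[$ has index $0$. He deduced the same for Riemannian products containing a minimal closed geodesic, and for some surfaces having a contact of infinite order with a flat cylinder. Zhou \cite{Zhou} recently treated all flat tori, and identified the cut locus as the origin of the Fourier coefficients with the wrong sign. On projective spaces, Bilyk, Matzke and Nathe \cite{BMN} posed the problem of finding the critical exponent.

In this article we obtain obstructions that require no flatness, product structure or symmetry. In dimension $n\geq3$ the index vanishes for \emph{every} complete metric on a manifold that is not $(n-2)$-connected (Theorem \ref{Thm:top}). Up to homeomorphism, the sphere is thus the only closed manifold of dimension $n\ge 3$ that carries a metric of positive index. In dimension $n\geq2$, a complete manifold with a cut point is either a round sphere or has index at most $1/\lceil\log_2(2n)\rceil$ (Theorem \ref{Thm:round}). Both theorems only use that $\exp(-\kappa d^{2H})$ is positive definite for one value of $\kappa$. They therefore also apply to exponential and Gaussian kernels of any bandwidth. For the Gaussian kernel on closed manifolds that are not simply connected, see Li \cite{Li}.

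Surfaces behave differently. Cylinders of revolution, and orientable hyperbolic surfaces other than the plane, have index $0$ (Theorem \ref{Thm:surf}, which contains Venet's theorem). On the other hand the projective plane has index exactly $1/2$ (Theorem \ref{Thm:RP2}), and there are nearly flat cylinders with index close to $1/3$ (Theorem \ref{Thm:pert}). We do not decide whether a non-round sphere of dimension $n\geq3$ can have a small positive index (see Remark \ref{Rem:open}).

As in \cite{Venet,Zhou} we test the kernel against rapidly oscillating measures. By the Cauchy--Schwarz inequality, the singularity of a positive definite kernel on the diagonal controls its singularities elsewhere. We deduce that the points joined to a given point by several minimal geodesics form a set of dimension less than $2$, which gives the topological statement. When this set contains curves, the kernel behaves like a Radon transform along them. We then borrow from the theory of these transforms \cite{CNSW,Seeger} the use of test functions adapted to the brackets of two vector fields.

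\subparagraph{Outline of the article} Section \ref{sec:gen} collects the facts we use. Section \ref{sec:main} contains the two main theorems and their proofs. Section \ref{sec:prod} treats products and surfaces with symmetries, Section \ref{sec:RP2} the projective plane, and Section \ref{sec:pert} perturbed cylinders.

\section{Generalities}\label{sec:gen}

Manifolds are $C^\infty$, connected, complete and without boundary. We denote by $d$ the geodesic distance of $M$ and by $n$ its dimension. Subsets carry the restricted distance. A round sphere may have any radius.

\paragraph{Admissible exponents} A symmetric kernel $K$ is \emph{positive definite} if all finite sums $\sum c_ic_jK(x_i,x_j)$ are nonnegative. It is \emph{negative definite} if they are nonpositive whenever $\sum c_i=0$. We call $\alpha\in]0,2]$ \emph{admissible} for $E\subset M$ if
$$K=\exp(-\kappa d^\alpha)$$
is positive definite on $E$ for at least one $\kappa>0$. By Schoenberg's theorem (see \cite{BCR}) this holds for all $\kappa$ when $\alpha\leq\beta_E$. It is therefore enough to bound admissible exponents.

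For complex measures with compact support in $E$ we set $B(\mu,\nu)=\iint K\,d\mu\,d\bar\nu$. When $K$ is positive definite on $E$,
\begin{equation}\label{CS}
|B(\mu,\nu)|^2\leq B(\mu,\mu)\,B(\nu,\nu).
\end{equation}
In a small chart $d^2(x,x+\zeta)$ is smooth and comparable to $|\zeta|^2$. Hence, for every multi-index $\gamma$,
\begin{equation}\label{diag}
\left|\partial_\zeta^\gamma\big(K(x,x+\zeta)-1\big)\right|\leq C_\gamma|\zeta|^{\alpha-|\gamma|}.
\end{equation}

\paragraph{The cut locus} For $y\neq x$, let $R_{x,y}\subset T_yM$ be the set of final velocities of the unit speed minimal geodesics from $x$ to $y$. Let $\Sigma_x$ be the set of $y$ for which $R_{x,y}$ has several elements. For $v$ in the unit tangent bundle $SM$, let $\gamma_v$ be the geodesic with initial velocity $v$ and $\rho(v)\in]0,\infty]$ its cut time. We use the following classical results.

\begin{enumerate}
\item[(G1)] Away from $x$, the function $d_x=d(x,\cdot)$ is locally, in charts, the sum of a concave function and a smooth one. The elements of $R_{x,y}$ are supergradients of $d_x$ at $y$, and the one-sided derivative of $d_x$ in a direction $e$ is $\min_{v\in R_{x,y}}\langle v,e\rangle$. Limits of minimal geodesics are minimal, so the minimal geodesic from $x$ to $y$ depends continuously on $y\in M\setminus\Sigma_x$. See \cite{MM,Sakai}.
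\item[(G2)] The function $\rho$ is continuous. The map $\iota(v)=-\gamma_v'(\rho(v))$ is an involution of $\{\rho<\infty\}$. It preserves $\rho$ and the multiplicity $k(v)=\dim\ker (d\exp_x)_{\rho(v)v}$. The function $t\mapsto\det(d\exp_x)_{tv}$ vanishes to order exactly $k(v)$ at $t=\rho(v)$. See \cite{Sakai,Warner}.
\item[(G3)] Outside a set of zero $(n-1)$-dimensional Hausdorff measure, the cut locus of $x$ consists of \emph{cleave points}. These are the points joined to $x$ by exactly two minimal geodesics, and conjugate to $x$ along neither. See Hebda \cite{Hebda} or \cite{AG}.
\item[(G4)] If for some $D>0$ the cut locus of every point is a single point at distance $D$, then $M$ is a round sphere. This is the Wiedersehen theorem of Green, Berger, Kazdan, Weinstein and Yang \cite{Green,Besse,Yang}.
\end{enumerate}

\section{Main results}\label{sec:main}

\begin{Thm}\label{Thm:top}
Let $n\geq3$. If some exponent is admissible for $M$, then $\pi_j(M)=0$ for $1\leq j\leq n-2$. In particular, if $M$ is not simply connected, or if $M$ is closed and not homeomorphic to $\mathbb S^n$, then
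$$\beta_M=0,$$
and $M$ indexes no $H$-fractional Brownian field for any $H>0$.
\end{Thm}

\begin{Thm}\label{Thm:round}
Let $n\geq2$. Assume that some point of $M$ has a nonempty cut locus, and that $M$ is not a round sphere. Then every admissible exponent, and hence $\beta_M$, is at most
$$\frac1{\lceil\log_2(2n)\rceil}.$$
In particular, for $1/4<H\leq1/2$, a closed manifold indexes an $H$-fractional Brownian field if and only if it is a round sphere.
\end{Thm}

The assumption on the cut locus holds whenever $M$ is not diffeomorphic to $\mathbb R^n$.

\subsection{Proof of Theorem \ref{Thm:top}}

\begin{Lem}\label{Lem:dim}
If $\alpha$ is admissible for $M$, then every $\Sigma_x$ has Hausdorff dimension at most $2-\alpha$.
\end{Lem}

\begin{proof}
It suffices to consider $\Sigma_x\cap U$, where $U$ is a ball relatively compact in a chart that avoids $x$ and satisfies \eqref{diag}. Fix an integer $p$ with $2p>n+2$. For a coordinate vector $e$, a point $y\in U$ and a small $\epsilon>0$, consider the central difference of order $2p$,
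$$\mu_{y,\epsilon}=\sum_{i=-p}^p(-1)^i\binom{2p}{p+i}\delta_{y+i\epsilon e}.$$
We have
\begin{equation}\label{atoms}
|B(\mu_{y,\epsilon},\mu_{y',\epsilon})|\leq C\epsilon^\alpha\left(1+|y-y'|/\epsilon\right)^{\alpha-2p}.
\end{equation}
Indeed these measures have mass zero, so $K$ may be replaced by $K-1$. We then use \eqref{diag} with $\gamma=0$ if $|y-y'|\leq4p\epsilon$, and with $|\gamma|=2p$ otherwise.

Let $y\in\Sigma_x\cap U$, and let $a_\pm$ be the one-sided derivatives of $K(x,\cdot)$ at $y$ in the directions $\pm e$. By (G1), $a_++a_-\neq0$ for at least one coordinate vector $e$. On the integers, the second central difference of $i\mapsto a_+\max(i,0)+a_-\max(-i,0)$ equals $a_++a_-$ at $0$ and vanishes elsewhere. Hence
$$|B(\delta_x,\mu_{y,\epsilon})|=\binom{2p-2}{p-1}|a_++a_-|\,\epsilon+o(\epsilon).$$
So $\Sigma_x\cap U$ is covered by the countably many sets
$$A_{e,l}=\{y\in U:\ |B(\delta_x,\mu_{y,\epsilon})|\geq\epsilon/l\ \text{ for all }\epsilon<1/l\},$$
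with $l$ a large integer.

Let $\epsilon<1/l$, and let $y_1,\dots,y_J\in A_{e,l}$ have mutual distances at least $\epsilon$. Choose signs so that $\mu=\sum_j\pm\mu_{y_j,\epsilon}$ satisfies $B(\delta_x,\mu)\geq J\epsilon/l$. Since $2p-\alpha>n$, summing \eqref{atoms} gives $B(\mu,\mu)\leq CJ\epsilon^\alpha$. As $B(\delta_x,\delta_x)=1$, inequality \eqref{CS} yields $J\leq Cl^2\epsilon^{\alpha-2}$. Each $A_{e,l}$ thus has upper box dimension at most $2-\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:top}]
Let $f:\mathbb S^j\to M$ be smooth, with $1\leq j\leq n-2$, and fix $x\in M$. Embed $M$ in some $\mathbb R^q$, and let $r$ be the projection of a tubular neighbourhood onto $M$. For $b$ in a small ball of $\mathbb R^q$, the formula $F(s,b)=r(f(s)+b)$ defines a submersion. Locally $F^{-1}(\Sigma_x)$ is the product of a part of $\Sigma_x$ with an open subset of $\mathbb R^{j+q-n}$. By Lemma \ref{Lem:dim} its dimension is at most $2-\alpha+j+q-n<q$. Its projection to the ball therefore misses some $b$.

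The map $F(\cdot,b)$ is homotopic to $f$ and avoids $\Sigma_x$. By (G1) it can be contracted to $x$ along minimal geodesics. Hence $\pi_j(M)=0$.

If $M$ is closed, the Hurewicz theorem and Poincar\'e duality show that it is a homotopy sphere. It is then homeomorphic to $\mathbb S^n$ by the theorems of Smale, Freedman and Perelman.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:round}}

We first find a smooth family of pairs of cut points. We then test $K$ against two oscillating measures placed near the two points of such a pair. The last step is to choose the charts in which these measures are built.

\subsubsection{A smooth piece of the cut locus}

The constant rank argument below is in the spirit of Warner \cite{Warner} and of Itoh and Tanaka \cite{IT}. Here both endpoints vary.

\begin{Lem}\label{Lem:piece}
Under the assumptions of Theorem \ref{Thm:round}, let $k$ be the minimum of $k(v)$ on $\{\rho<\infty\}$. Then $k\leq n-2$, and there is a submanifold $Z\subset M\times M$ of dimension $2n-1-k$ such that:
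\begin{enumerate}
\item[(a)] the restriction of $d$ to $Z$ is smooth and positive, and both projections $Z\to M$ are submersions;
\item[(b)] for $(x,y)\in Z$, the set $R_{x,y}$ has at least two elements and contains a submanifold of dimension $k$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose $k=0$. Then $\exp_x$ is a local diffeomorphism near some $\rho(v)v$. The graph of $\rho$ over an open subset of $S_xM$ has positive $(n-1)$-dimensional measure, so by (G3) $x$ has a cleave point $y$. Near $(x,y)$ we have $d=\min(d_1,d_2)$, where $d_1$ and $d_2$ are the lengths of two smooth families of geodesics. Their gradients differ in each of the two variables, so $Z=\{d_1=d_2\}$ is as required.

Suppose $k\geq1$. The set $\mathcal O=\{v:\rho(v)<\infty,\ k(v)=k\}$ is open by upper semicontinuity of the multiplicity. On $\mathcal O$, the continuous function $\rho(v)$ is a simple zero of $\partial_t^{k-1}\det(d\exp_x)_{tv}$. It is therefore smooth, and $\iota$ is a diffeomorphism of $\mathcal O$. By Gauss' lemma the kernels of $(d\exp_x)_{\rho(v)v}$ are orthogonal to $v$. They form a smooth distribution of rank $k$ on $\mathcal O\cap S_xM$.

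We claim that $d\rho$ vanishes on this distribution. Otherwise there is a curve $v(s)$ tangent to it along which $\rho$ has positive derivative. The curve $y(s)=\exp_x(\rho(v(s))v(s))$ has speed $\frac d{ds}\rho(v(s))$. Following $\gamma_{v(0)}$ up to $y(0)$, and then this curve up to $y(s)$, gives a path of length $\rho(v(s))=d(x,y(s))$. This path is a minimal geodesic extending $\gamma_{v(0)}$ beyond its cut time, a contradiction.

By the claim and Gauss' lemma, the kernel of the differential of
$$\Pi(v)=\big(\gamma_v(0),\gamma_v(\rho(v))\big)$$
is exactly this distribution. So $\Pi$ has constant rank $2n-1-k$ on $\mathcal O$, and maps a small open set submersively onto a submanifold $Z$. We have $d\circ\Pi=\rho$, and the components of $\Pi$ are the submersion $SM\to M$ and its composition with $\iota$. This gives (a). The images under $-\iota$ of the fibres of $\Pi$ give (b).

It remains to exclude $k=n-1$. In that case $\mathcal O=\{\rho<\infty\}$, and $\rho$ and $\Pi$ are locally constant on each $\mathcal O\cap S_xM$. Since $\rho$ is continuous and $S_xM$ is connected, $\rho$ has a constant value $D(x)$ on $S_xM$. One of these values is finite, so $M$ is compact and all of them are finite. The cut locus of each $x$ is then a single point $x^*$, and $d(x,y)+d(y,x^*)=D(x)$ for all $y$. Consequently
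$$2D(x)=d(x,y)+d(y,x^*)+d(x,y^*)+d(y^*,x^*)=2D(y).$$
By (G4) $M$ is a round sphere, contrary to our assumption.
\end{proof}

Let $Z$ be a submanifold of dimension $n+1$ satisfying (a), and let $z=(x,y)\in Z$. The set $Z_x=\{y':(x,y')\in Z\}$ is a curve. Let $\tau$ be a unit tangent vector to it at $y$, and $c$ the derivative of $d_x|_{Z_x}$ along $\tau$. By (G1),
\begin{equation}\label{Sz}
R_z\subset S_z:=\{v\in T_yM:\ |v|=1,\ \langle v,\tau\rangle=c\}.
\end{equation}
We call $Z$ a \emph{ridge} if $|c|<1$ and $R_z=S_z$ for every $z\in Z$. When $n=2$ this just says that $R_z$ has two elements. On a surface, the hypersurface $\{d_1=d_2\}$ through a cleave pair is thus a ridge.

\begin{Lem}\label{Lem:ridge}
If moreover some exponent is admissible for $M$, then in Lemma \ref{Lem:piece} we have $k=n-2$ and $Z$ is a ridge.
\end{Lem}

\begin{proof}
The submanifold $Z_x\subset\Sigma_x$ has dimension $n-1-k\geq1$, so $k=n-2$ by Lemma \ref{Lem:dim}. By (b) we have $|c|<1$, and we may assume $n\geq3$. Then $R_z$ contains an open part of the sphere $S_z$. Hence there are a vector $v_0$ and $\eta>0$ such that the convex hull of $R_z$ contains $v_0-\eta\omega$ for every $\omega$ in the unit sphere $\Omega$ of $\tau^\perp$.

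We use normal coordinates at $y$. For small $q\notin\Sigma_x$, let $G(q)$ be the Euclidean gradient of $d_x$ at $q$. By (G1), $G$ is continuous and bounded, its cluster values at $0$ lie in $R_z$, and
$$\langle G(q)-v,q\rangle\leq C|q|^2$$
for all $v$ in the convex hull of $R_z$.

For small $r>0$, the set of differences $\Sigma_x-r\Omega$ has dimension less than $n$ by Lemma \ref{Lem:dim}. So there is $b_r$ with $|b_r|\leq r^2$ such that $b_r+r\Omega$ avoids $\Sigma_x$. Taking $v=v_0-\eta\omega$ above, we obtain
$$\langle G(b_r+r\omega)-v_0,\omega\rangle\leq-\eta+O(r)<0\qquad(\omega\in\Omega).$$
Project $G(b_r+r\omega)-v_0$ onto $\tau^\perp$ and normalise it. The resulting map $\Omega\to\Omega$ is homotopic to $-\mathrm{id}$, hence surjective. Letting $r\to0$, we see that every half-line issued from $v_0$ and orthogonal to $\tau$ meets $R_z$. Such a half-line meets $S_z$ exactly once, so $R_z=S_z$.
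\end{proof}

\subsubsection{Oscillating measures along a ridge}

In this part $Z$ is a ridge and $z_0=(x_0,y_0)\in Z$. We consider charts $x=(x_1,x')$ and $y=(y_1,y')$ of $M$, centred at $x_0$ and $y_0$, in which
\begin{equation}\label{graph}
Z=\{y'=x'+P(x,y_1)\},\qquad P=(P_2,\dots,P_n).
\end{equation}
Set $N=y'-x'-P(x,y_1)\in\mathbb R^{n-1}$. Then $z=(x,y_1)$ is a chart of $Z$, and $(z,N)$ is a chart of $M\times M$.

\begin{Lem}\label{Lem:form}
Near $z_0$ we have
$$K=\ell_z(N)+|A_zN|+T(z,N),\qquad|\partial_N^\gamma T|\leq C_\gamma|N|^{2-|\gamma|},$$
where $\ell_z$ is an affine function, $A_z$ is an invertible matrix, and both depend smoothly on $z$.
\end{Lem}

\begin{proof}
The spheres $S_z$ form a smooth bundle over $Z$. For $z=(x,y)\in Z$ and $v\in S_z$, put $\Psi(z,v,r)=(x,\exp_y(-rv))$. Since $v\in R_z$, we have $d\circ\Psi=d(z)-r$ for small $r\geq0$.

Write $N\circ\Psi=r\,\Theta(z,v,r)$ with $\Theta$ smooth. Then $\Theta(z,v,0)=-\partial_yN(v)$, and the kernel of $\partial_yN$ is $\mathbb R\tau$. So $\Theta(z,\cdot,0)$ maps $S_z$ diffeomorphically onto an ellipsoid centred at $0$. By the inverse function theorem,
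$$(z,v,r)\longmapsto\big(x,\ y_1\circ\Psi,\ \Theta/|\Theta|,\ r|\Theta|\big)$$
is a diffeomorphism between neighbourhoods of $\{z_0\}\times S_{z_0}\times\{0\}$ and $\{z_0\}\times\mathbb S^{n-2}\times\{0\}$. It preserves the sign of the last variable. Hence $d$ and $K$ are smooth functions of $(z,N/|N|,|N|)$ up to $|N|=0$.

We expand $K$ to first order in $|N|$. The remainder satisfies the bounds required of $T$. By (G1), the first order term of $d$ is
$$c\langle\tau,e\rangle-\sqrt{1-c^2}\,\big|e-\langle e,\tau\rangle\tau\big|,\qquad e=\textstyle\sum_{i\geq2}N_i\partial_{y_i}.$$
As $\tau$ is transverse to the level sets of $y_1$, this is a linear form minus a Euclidean norm of $N$. Since $K$ is a function of $d$ with negative derivative, the lemma follows.
\end{proof}

\begin{Lem}\label{Lem:osc}
Let $m$ and $w_1,\dots,w_n$ be integers with $1=w_1\leq w_i\leq m$. Give $x_i$ the weight $w_i$ and $y_1$ the weight $1$. Assume that every monomial in the Taylor series of $P_i$ at $0$ has degree at least $2$ and weight at least $w_i$, and that those of $P_n$ have weight at least $m$. If $\alpha$ is admissible for a neighbourhood of $\{x_0,y_0\}$, then $\alpha\leq1/m$.
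\end{Lem}

\begin{proof}
Fix $\eta\in]0,1[$. For $L\to0^+$ set
$$\epsilon_i=L^{w_i+2\eta},\qquad V=\epsilon_1\cdots\epsilon_n,\qquad\lambda=L^{-m-3\eta}.$$
Then $\lambda\epsilon_i\geq L^{-\eta}$. On the box $|x_i|\leq\epsilon_i$, $|y_1|\leq\epsilon_1$, Taylor's formula gives
\begin{equation}\label{small}
P_i=O(L^{w_i+4\eta})=o(\epsilon_i),\qquad\lambda P_n=O(L^\eta).
\end{equation}
Take $a\in C_c^\infty(]-1,1[^n)$ with $a\geq0$ and $a(0)>0$, and put $a_L(x)=a(x_1/\epsilon_1,\dots,x_n/\epsilon_n)$. We apply \eqref{CS} to the measures
$$\mu=a_L(x)e^{i\lambda x_n}dx\ \text{ near }x_0,\qquad\nu=a_L(y)e^{i\lambda y_n}dy\ \text{ near }y_0.$$

We need two facts on Fourier transforms in $\mathbb R^q$. First, if $f$ has compact support and $|\partial^\gamma f(\zeta)|\leq C_\gamma|\zeta|^{b-|\gamma|}$ with $b>0$, then
\begin{equation}\label{F1}
\hat f(\xi)=O(|\xi|^{-q-b}).
\end{equation}
Indeed the dyadic piece of $f$ at scale $2^{-j}$ contributes $O\big(2^{-j(q+b)}(1+2^{-j}|\xi|)^{-l}\big)$ for every $l$. Second, if $e$ is the last basis vector,
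\begin{equation}\label{F2}
\int f(\zeta)g(\zeta)e^{-i\lambda\langle e,\zeta\rangle}d\zeta=(2\pi)^{-q}\int\hat f(\lambda e-\xi)\,\hat g(\xi)\,d\xi.
\end{equation}
Below $g$ is a translate of $a_L$ or of $a_L(y_1,\cdot)$. Thus $\|\hat g\|_{L^1}=O(1)$. Since $\lambda\epsilon_i\geq L^{-\eta}$, the integral of $|\hat g|$ over $|\xi|\geq\lambda L^{\eta/2}$ is smaller than any power of $L$. We denote by $\chi$ a fixed cutoff function with small support, equal to $1$ near $0$.

To estimate $B(\mu,\mu)$, fix $x$ and take $q=n$, $f(\zeta)=\chi(\zeta)K(x,x+\zeta)$ and $g(\zeta)=a_L(x+\zeta)$. By \eqref{diag} and \eqref{F1}, the integral \eqref{F2} is $O(\lambda^{-n-\alpha})$ uniformly in $x$. We integrate against $a_L(x)dx$, and argue in the same way for $\nu$:
\begin{equation}\label{upper}
B(\mu,\mu)+B(\nu,\nu)=O(V\lambda^{-n-\alpha}).
\end{equation}

For the mixed term we write
$$B(\mu,\nu)=\iint a_L(x)e^{-i\lambda P_n}\left(\int K\;a_L(y_1,x'+P+N)\,e^{-i\lambda N_n}\,dN\right)dx\,dy_1.$$
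Take $q=n-1$ and $f(N)=\chi(N)K(z,N)$. Away from the origin, the Fourier transform of $|N|$ on $\mathbb R^{n-1}$ is $-c_n|\xi|^{-n}$ with $c_n>0$. Lemma \ref{Lem:form} and \eqref{F1} therefore give, uniformly in $z$ as $|\xi|\to\infty$,
$$\hat f(\xi)=-c_n|\det A_z|^{-1}\big|(A_z^{\mathsf T})^{-1}\xi\big|^{-n}+O(|\xi|^{-n-1}).$$
By \eqref{F2} and \eqref{small}, the inner integral is $\lambda^{-n}\big(c_0\,a_L(y_1,x')+o(1)\big)$ uniformly on the box, with a constant $c_0\neq0$. Since $\lambda P_n\to0$, we get
$$B(\mu,\nu)=\epsilon_1V\lambda^{-n}\left(c_0\iint a(x)\,a(y_1,x')\,dx\,dy_1+o(1)\right).$$
The last integral is positive. Together with \eqref{CS} and \eqref{upper} this gives $\epsilon_1=O(\lambda^{-\alpha})$, that is $\alpha(m+3\eta)\leq1+2\eta$. We conclude by letting $\eta\to0$.
\end{proof}

\subsubsection{Final steps of the proof}

Near any point of a ridge $Z$, we choose nonvanishing vector fields $X$ and $Y$ on $Z$ such that $X$ moves only $x$ and $Y$ moves only $y$. We count them as brackets of length $1$.

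\begin{Lem}\label{Lem:brackets}
Let $Z$ be a ridge, $z_0=(x_0,y_0)\in Z$, and let $E$ be a neighbourhood of $\{x_0,y_0\}$.
\begin{enumerate}
\item[(i)] If near $z_0$ there is a smooth function $\varphi$ on $Z$ with $d\varphi\neq0$ and $X\varphi=Y\varphi=0$, then no exponent is admissible for $E$.
\item[(ii)] Suppose that the brackets of $X$ and $Y$ of length at most $m$ span $T_{z_0}Z$, and that $m$ is minimal. Then the exponents admissible for $E$ are at most $1/m$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Locally $\varphi$ is a function of $x$ alone, and also of $y$ alone. We take $\varphi-\varphi(z_0)$ both as $x_n$ and as $y_n$. A covector at $z_0$ that annihilates $X$ and $Y$ is pulled back from both factors. We can therefore complete the two charts so that, at $z_0$ and on $Z$, we have $dx_i=dy_i$ for $i\geq2$, $Xx_1\neq0$ and $Yy_1\neq0$. Then \eqref{graph} holds with $P(0)=0$, $dP(0)=0$ and $P_n\equiv0$. Lemma \ref{Lem:osc} applies with all $w_i=1$ and with $m$ arbitrarily large.

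(ii) Choose brackets $W_2,\dots,W_n$ of lengths $w_2\leq\dots\leq w_n=m$ with the following property. For each $j$, the members of the frame $(X,Y,W_2,\dots,W_n)$ of length at most $j$ form, at $z_0$, a basis of the span of all brackets of length at most $j$.

The \emph{order} of a function at $z_0$ is the least number of derivatives along $X$ and $Y$ needed to obtain a nonzero value at $z_0$. Consider a chart centred at $z_0$ and dual to the frame at $z_0$, and give each coordinate the length of the corresponding bracket as its weight. The chart is \emph{privileged} if the order of each coordinate equals its weight. We use two standard facts \cite[Chapter 2 and Appendix B]{Jean}. Composing the flows of the frame, in any order, gives a privileged chart. In a privileged chart, the order of a smooth function is the least weight of a monomial in its Taylor series.

Consider the two privileged charts
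$$e^{tY}e^{x_1X}e^{x_2W_2}\cdots e^{x_nW_n}z_0\qquad\text{and}\qquad e^{sX}e^{y_1Y}e^{y_2W_2}\cdots e^{y_nW_n}z_0.$$
The $x_i$ are constant along $Y$, so they form a chart of $M$ at $x_0$. Likewise the $y_i$ form a chart of $M$ at $y_0$. The chart $(x,y_1)$ of $Z$ is again privileged. For $i\geq2$, the function $P_i=y_i-x_i$ on $Z$ has order at least $w_i$ and zero differential at $z_0$. So Lemma \ref{Lem:osc} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:round}]
Let $\alpha$ be admissible. By Lemma \ref{Lem:ridge} there is a ridge $Z$. Choose $z_0\in Z$ at which the span of all brackets of $X$ and $Y$ has maximal dimension. This dimension is constant near $z_0$. If it were less than $n+1$, Frobenius' theorem would provide a function as in Lemma \ref{Lem:brackets}(i), which is impossible. So Lemma \ref{Lem:brackets}(ii) applies, and $\alpha\leq1/m$.

The brackets of length $j\geq2$ are linear combinations of the $2^{j-2}$ brackets $[U_1,[\dots[U_{j-2},[X,Y]]\dots]]$ with $U_i\in\{X,Y\}$. Hence
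$$n+1\leq2+\sum_{j=2}^m2^{j-2}=2^{m-1}+1,$$
which means $m\geq\log_2(2n)$. The last assertion follows because round spheres have index $1$.
\end{proof}

\begin{Rem}\label{Rem:open}
We do not know whether round spheres are the only closed manifolds of dimension $n\geq3$ with positive index. Any other example would be very special. It would be homeomorphic to a sphere. By Lemma \ref{Lem:ridge}, the cut point of each of its geodesics would be conjugate with multiplicity at least $n-2$. Finally, none of its ridges could carry a function as in Lemma \ref{Lem:brackets}(i).
\end{Rem}

\section{Riemannian products and surfaces with symmetries}\label{sec:prod}

For complete factors, the minimal closed geodesic required in \cite[Theorem 2]{Venet} can be replaced by a single cut point.

\begin{Thm}
Let $M_1$ and $M_2$ have positive dimensions, and assume that some point of $M_1$ has a nonempty cut locus. Then no exponent is admissible for $M_1\times M_2$, and $\beta_{M_1\times M_2}=0$.
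\end{Thm}

\begin{proof}
We have $\Sigma_{(x,p)}\supset\Sigma_x\times M_2$. If $M_1$ is neither a circle nor a round sphere, some $\Sigma_x$ contains a curve by Lemma \ref{Lem:piece}, and Lemma \ref{Lem:dim} concludes. That lemma also concludes when $M_1$ is a circle or a round sphere and $\dim M_2\geq2$. In the remaining case, the pairs $((x,p),(-x,q))$ with $p$ and $q$ in a short interval form a ridge. Lemma \ref{Lem:brackets}(i) applies with any coordinate of $x$ as $\varphi$.
\end{proof}

\begin{Thm}\label{Thm:surf}
The following spaces have no admissible exponent, and so have index $0$:
\begin{enumerate}
\item[(a)] every band $\mathbb S^1\times]h_0,h_1[$ in the cylinder $\mathbb S^1\times\mathbb R$ with a metric $f(h)^2d\theta^2+dh^2$, where $f$ is any smooth positive function;
\item[(b)] every orientable surface of constant nonpositive curvature that is not simply connected.
\end{enumerate}
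\end{Thm}

\begin{proof}
(a) Two points on opposite meridians are fixed by a reflection whose fixed set is the disjoint union of these meridians. A unique minimal geodesic between them would lie in that set, so there are at least two. By (G3) the band contains a cleave pair of this kind. The ridge through this pair coincides locally with the hypersurface $\theta'=\theta+\pi$. Lemma \ref{Lem:brackets}(i) applies with $\varphi=\theta$.

(b) There are cut points but no conjugate points, so the case $k=0$ of Lemma \ref{Lem:piece} gives a ridge. In the universal cover its equation is $\tilde d(x,y)=\tilde d(x,\sigma y)$ for some deck transformation $\sigma\neq\mathrm{id}$. This isometry preserves the orientation and has no fixed point. It is therefore a translation $\theta\mapsto\theta+\theta_0$ in global coordinates where the metric is $f(h)^2d\theta^2+dh^2$, with $f(h)$ equal to $1$, $\cosh h$ or $e^h$. For fixed heights, $\tilde d$ is a strictly increasing function of $|\theta-\theta'|$. So $\theta-\theta'=\theta_0/2$ on the ridge, and we again take $\varphi=\theta$.
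\end{proof}

\section{The projective plane}\label{sec:RP2}

The next result shows that Theorem \ref{Thm:round} is optimal for $n=2$, and that the vanishing statement of Theorem \ref{Thm:top} needs $n\geq3$.

\begin{Thm}\label{Thm:RP2}
The round projective plane has fractional index $1/2$.
\end{Thm}

\begin{proof}
The upper bound is given by Theorem \ref{Thm:round}. The distance is $\arccos|\langle x,y\rangle|$ for $x,y\in\mathbb S^2$. By Schoenberg's theorem on spheres \cite{Schoenberg}, it suffices to prove that
$$b_j=\int_0^{\pi/2}\theta^{1/2}P_{2j}(\cos\theta)\sin\theta\,d\theta\leq0\qquad(j\geq1),$$
where $P_{2j}$ now denotes the Legendre polynomial. With the notation $(\cdot)_j$ for rising factorials, recall that $p_j:=|P_{2j}(0)|=(1/2)_j/j!\geq(4j)^{-1/2}$.

Let $u(\theta)=\theta^{-1/2}\sin\theta$. Legendre's equation and two integrations by parts give
\begin{equation}\label{leg}
-4j(2j+1)\,b_j=\int_0^{\pi/2}u'(\theta)P_{2j}(\cos\theta)\,d\theta-\sqrt{2/\pi}\,P_{2j}(0).
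\end{equation}
We write $u'(\theta)=\frac12(\sin\theta)^{-1/2}-q(\theta)\sin\theta$, where
$$q(\theta)=\theta^{-3/2}\left[(1-\theta\cot\theta)+\tfrac12\big((\theta/\sin\theta)^{3/2}-1\big)\right].$$
The Taylor series of $1-\theta\cot\theta$ and of $\log(\theta/\sin\theta)$ start with $\theta^2$ and have nonnegative coefficients. So $q$ increases from $0$ to $q(\pi/2)=\frac12(1+(2/\pi)^{3/2})<0.8$. We have $\int_0^1P_{2j}=0$ and $\int_0^1P_{2j}^2=1/(4j+1)$. Applying the Cauchy--Schwarz inequality to $q-0.4$, we get
$$\left|\int_0^{\pi/2}q(\theta)P_{2j}(\cos\theta)\sin\theta\,d\theta\right|\leq\frac{0.4}{\sqrt{4j+1}}\leq0.4\,p_j.$$

Next let $I=\int_0^{\pi/2}(\sin\theta)^{-1/2}d\theta$, so that $I\geq2\sqrt{\pi/2}$. We integrate the polynomial $P_{2j}(\cos\theta)={}_2F_1(-j,j+\frac12;1;\sin^2\theta)$ term by term and use the Pfaff--Saalsch\"utz formula:
$$\int_0^{\pi/2}\frac{P_{2j}(\cos\theta)}{\sqrt{\sin\theta}}\,d\theta=I\cdot{}_3F_2\big(-j,j+\tfrac12,\tfrac14;1,\tfrac34;1\big)=I\,\frac{(\frac12-j)_j(\frac34)_j}{j!\,(\frac14-j)_j}=I\,p_j.$$
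The right side of \eqref{leg} is thus at least $\big(\sqrt{\pi/2}-\sqrt{2/\pi}-0.4\big)p_j>0.05\,p_j$, and $b_j<0$.
\end{proof}

\begin{Rem}
On a projective space, the uniform measure maximises $\iint d^\alpha\,d\mu\,d\mu$ among probability measures exactly when $d^\alpha$ is negative definite. The transition value asked for in \cite{BMN} is therefore $1/2$ on $\mathbb{RP}^2$. By Theorem \ref{Thm:top} it is not positive on $\mathbb{RP}^3$. The numerical experiments reported there had suggested at least $0.59$ and $0.125$ respectively.
\end{Rem}

\section{Perturbation of the product metric}\label{sec:pert}

We finally show that rotational symmetry cannot be dropped from Theorem \ref{Thm:surf}(a). On $\mathbb S^1\times\mathbb R$ consider the metrics
$$g_t=(1+tf)^2d\theta^2+dh^2,\qquad f(\theta,h)=h^2(2+\sin\theta)+(h-\sin h)\cos\theta.$$

\begin{Thm}\label{Thm:pert}
For every sufficiently small $t>0$, the bands $C_\varepsilon=\mathbb S^1\times]-\varepsilon,\varepsilon[$ endowed with $g_t$ satisfy
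$$\beta_{C_\varepsilon}\leq\frac13\qquad\text{and}\qquad\lim_{\varepsilon\to0}\beta_{C_\varepsilon}=\frac13.$$
\end{Thm}

\begin{proof}
We have $\partial_h^2f\geq1$, and $f=\partial_hf=0$ at $h=0$. So $g_t$ is complete with nonpositive curvature, and $|h|$ is the distance to the closed geodesic $h=0$. The bands are thus convex, and their intrinsic and restricted distances agree.

On a narrow band, $d$ is smooth except on the diagonal and on a ridge $Z=\{d_+=d_-\}$, where $d_\pm$ are the lengths of the geodesics going round in the two directions. By the implicit function theorem, $Z$ has an equation
$$\theta'=G(\theta,h,h')=\theta+\pi+t\,S(t,\theta,h,h')$$
with $S$ smooth in all its variables. With $h_s=h+(h'-h)s/\pi$, the first variation of length gives
\begin{align*}
S(0,\theta,h,h')&=\frac12\int_0^\pi\big(f(\theta-s,h_s)-f(\theta+s,h_s)\big)\,ds\\
&=\int_0^\pi\big((h_s-\sin h_s)\sin\theta-h_s^2\cos\theta\big)\sin s\,ds.
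\end{align*}
In the chart $(\theta,h,h')$ of $Z$ we take $X=\partial_h-(G_h/G_\theta)\partial_\theta$ and $Y=\partial_{h'}$. Then $[X,Y]=tW\partial_\theta$, where $W=\partial_h\partial_{h'}S|_{t=0}+O(t)$ in the $C^1$ norm. At $h=h'=0$ we find, with constants $c_1,c_2>0$,
$$W=-c_1\cos\theta+O(t),\qquad XW=c_2\sin\theta+O(t),\qquad YW=c_2\sin\theta+O(t).$$
Fix a small $t>0$. Then $W$ vanishes somewhere on the curve $h=h'=0$. On a narrow enough band, $XW$ and $YW$ are nonzero wherever $W=0$. Lemma \ref{Lem:brackets}(ii) with $m=3$ gives $\beta_{C_\varepsilon}\leq1/3$.

Now fix $0<\alpha<1/3$ and set $s=1+\alpha/2$. On this band the operator with kernel $-d^\alpha$ is, up to a smooth kernel, the sum of two terms. The diagonal contributes a classical pseudodifferential operator with principal symbol $c|\xi|^{-2s}$, where $c>0$. The ridge contributes a kernel $b\,|\theta'-G|$ with $b$ smooth. This is a Fourier integral operator of order $-5/2$ associated with the conormal bundle of $Z$.

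The Jacobians of the two projections of this bundle to $T^*M$ are nonzero multiples of $W$. Where $W=0$, the kernels of their differentials lie over $Y$ and $X$ respectively. Both projections therefore have at most fold singularities. By the theorem of Melrose and Taylor \cite{MT}, such an operator loses at most $1/6$ of a derivative on $L^2$ Sobolev spaces, compared with the nondegenerate case. Ours thus gains $5/2-1/6=7/3>2s$ derivatives.

Consequently, on real distributions $u\in H^{-s}$ supported in a fixed narrow closed band,
$$Q(u):=-\langle d^\alpha,u\otimes u\rangle=\|u\|^2+Q'(u),$$
where $\|\cdot\|$ is a Hilbert norm equivalent to that of $H^{-s}$ and $Q'$ is a compact quadratic form. As $s>1$, this space contains the finitely supported measures.

Suppose that $d^\alpha$ is negative definite on no $C_\varepsilon$. Then there are finitely supported measures $u_j$ on $C_{1/j}$, of mass zero, with $\|u_j\|=1$ and $Q(u_j)<0$. A weak limit $u$ of a subsequence has mass zero and satisfies $\|u\|\leq1$ and $Q'(u)\leq-1$. Hence $u\neq0$ and $Q(u)\leq0$.

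The distribution $u$ is supported on the circle $h=0$. Since $s<3/2$, it has the form $u_0(\theta)\otimes\delta_0(h)$ with $u_0\in H^{1/2-s}(\mathbb S^1)$. On that circle $d$ is the usual distance, so $Q(u)$ is a positive multiple of
$$\sum_{l\geq1}|\hat u_0(l)|^2\,\frac\alpha l\int_0^\pi\theta^{\alpha-1}\sin(l\theta)\,d\theta.$$
Each integral is positive because $\theta^{\alpha-1}$ is positive and strictly decreasing. So $Q(u)>0$, a contradiction. Therefore $\beta_{C_\varepsilon}\geq\alpha$ for all small $\varepsilon$.
\end{proof}

\end{document}
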